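\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{nota}{Notations}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\MN}{\mathcal{N}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\MU}{\mathcal{U}}
\newcommand{\MW}{\mathcal{W}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dev}{dev}

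\begin{document}

\title{Complex H\'enon maps with Julia sets of positive volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the forward Julia set of a polynomial automorphism of $\C^2$ can have positive Lebesgue measure. Such H\'enon maps exist for every Jacobian $b$ with $0<|b|<1$, and they exist in the quadratic family when $|b|$ is small. In the examples, a subset of the Julia set of positive volume is attracted by a Cantor set. The proof perturbs the Feigenbaum map of Avila and Lyubich and shows that the drift of orbits towards small scales survives the perturbation.
\end{abstract}

\maketitle

\section{Introduction}

A (complex) \emph{H\'enon map} is a polynomial automorphism of $\C^2$ of the form
\[
H(x,y)=(Q(x)-by,\,x),
\]
where $Q$ is a polynomial of degree at least two and $b\neq0$ is the \emph{Jacobian}. Let $K^+$ be the set of points with bounded forward orbit. Its boundary $J^+$ is the \emph{forward Julia set}. It is closed, nowhere dense and invariant under $H^{\pm1}$, and it contains the stable manifold of every saddle cycle \cite{BS91}.

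In one variable, the question whether a polynomial Julia set can have positive area goes back to Fatou. Buff and Ch\'eritat \cite{BC12} found the first examples, and Avila and Lyubich \cite{AL22} found Feigenbaum examples. Both constructions rest on the near-parabolic renormalization of Inou and Shishikura \cite{IS08}.

These results do not answer the corresponding question for $J^+$. The map $H$ degenerates to $Q$ as $b\to0$, but positive area is not an open property, and $H$ has no critical point whose orbit one could control. To our knowledge, no H\'enon map whose Julia set has positive four-dimensional measure was known. The purpose of this paper is to construct such maps.

\subsection{The main result}

\begin{defi}
A \emph{wild Cantor set} of a H\'enon map is a Cantor set $\MO\subset\C^2$ such that $\{\bz\in J^+:\omega(\bz)=\MO\}$ has positive volume. Here $\omega(\bz)$ is the set of limit points of the forward orbit of $\bz$.
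\end{defi}

\begin{mainthm}
\begin{enumerate}
\item For every $b$ with $0<|b|<1$, there is a H\'enon map of Jacobian $b$ which has a wild Cantor set. In particular, its Julia set $J^+$ has positive volume.
\item For every $d\geq2$ there is $b_d>0$ such that, if $0<|b|<b_d$, this map can be chosen of degree $d$. For $d=2$ it has the form $(x^2+c-by,\,x)$.
\end{enumerate}
\end{mainthm}

If $|b|>1$, then $K^+$ has zero volume \cite{FM89}. Hence we obtain:

\begin{cor}
Let $b\neq0$ and $|b|\neq1$. There is a H\'enon map of Jacobian $b$ whose forward Julia set has positive volume if and only if $|b|<1$.
\end{cor}

The conservative case $|b|=1$ is not treated here.

\subsection{Earlier work and the method}

For hyperbolic H\'enon maps, $J^+$ has Hausdorff dimension less than four (see \cite{VW96}, \cite{Wol00}). Berger and Biebler \cite{BB23} constructed H\'enon maps with wandering Fatou components. These give non-classical behavior on a set of positive volume, but that set lies in the interior of $K^+$. The a priori bounds of \cite{IS08} have been extended to higher local degrees \cite{Yan15}, \cite{Che22} and to all rotation numbers \cite{DL22}, with applications to area in \cite{Lim26}. These extensions concern one variable.

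Our scheme shares the idea of stability under perturbation with the passage from parabolic to near-parabolic renormalization in Inou--Shishikura \cite{IS08} and Yang \cite{Yan15}. There, the renormalization of a map is shown to be defined on a strictly larger domain than the one required of the map itself. This margin makes the operator well defined on perturbed maps, and it leads to contraction in all directions but one. A condition on the remaining parameter then gives maps which can be renormalized infinitely often. In our setting the Jacobian is the perturbation. The operator is the quadratic-like renormalization at the Avila--Lyubich map, so the parabolic invariant class enters only through \cite{AL22}.

Renormalization of strongly dissipative maps goes back to \cite{CEK81}. The coordinates used in \S\ref{sec-renorm} are those of de Carvalho--Lyubich--Martens \cite{CLM05} and Hazard \cite{Haz11}, written for complex maps. Infinitely renormalizable H\'enon maps are not rigid, and their topology varies with the Jacobian \cite{CLM05}, \cite{LM11}. So we do not try to transport area by a conjugacy.

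Instead we regard an orbit as a random walk on the renormalization levels. This viewpoint is due to \cite{BKNS96} and \cite{AL08}, and the stability of such walks under perturbations in real dimension one was studied in \cite{MS14}. The new ingredient is Proposition \ref{prop-cover}. It converts positive area of the Feigenbaum Julia set into a weighted covering by univalent branches, with an exponential tail. This is strong enough to be lifted to $\C^2$, after discarding at level $n$ an exponentially small set of orbits which pass too close to the postcritical set.

\begin{nota}
We write $\D(a,r)$ for a round disk, $D^2=D\times D$, and $\pi_1,\pi_2$ for the coordinate projections of $\C^2$, which carries the maximum norm. Norms of functions are supremum norms. A function $g$ is \emph{normalized} if $g'(0)=0$ and $g''(0)=2$. We put $Q_c(z)=z^2+c$.
\end{nota}

\section{The Feigenbaum map and preliminaries of $f$}

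\subsection{The results that we quote}

For quadratic-like maps and their renormalization, see \cite{DH85}, \cite{McM94}.

\begin{thm}[{\cite{AL22}}]\label{thm-AL}
There is $c_*\in\C$ such that $Q_{c_*}$ is infinitely renormalizable with stationary primitive combinatorics, has a priori bounds, and has a Julia set of positive area.
\end{thm}

Let $p_0$ be the period of this combinatorics and let $R_0$ be the corresponding renormalization operator on normalized quadratic-like germs. The next theorem summarizes the theory of Sullivan, McMullen and Lyubich for stationary combinatorics with a priori bounds. For bounded primitive combinatorics these bounds always hold \cite{Kah06}.

\begin{thm}[{\cite{McM96}, \cite{Lyu99}}]\label{thm-hyp}
There is a normalized quadratic-like map $f$, hybrid equivalent to $Q_{c_*}$, such that $f(z)=\lambda_0^{-1}f^{p_0}(\lambda_0z)$ near its filled Julia set $K$, where $0<|\lambda_0|<1$. Moreover:
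\begin{enumerate}
\item There is a neighborhood $\MN$ of $K$ such that $R_0^mf$ for $m\geq1$, and $R_0^mQ_{c_*}$ for large $m$, are represented by quadratic-like rescaled iterates whose domains contain $\MN$. We have $R_0^mQ_{c_*}\to f$ uniformly on $\MN$.
\item Let $D\Subset\MN$ be a Jordan neighborhood of $K$. Suppose that $R=R_0^m$ sends the normalized bounded holomorphic functions on $D$ which are close to $f$ to functions on a fixed neighborhood of $\overline D$. Then $DR(f)$ has one simple eigenvalue of modulus larger than $1$, and the rest of its spectrum lies in the open unit disk. The local stable manifold of $f$ lies in the hybrid class of $f$.
\end{enumerate}
\end{thm}

Quasiconformal maps preserve null sets, so $K$ has positive area. It is nowhere dense and equals the Julia set of $f$. We also use the following standard fact (see \cite[Theorem 3.9]{McM94}, and apply the hybrid conjugacy):
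\begin{equation}\label{equ-attr}
\text{the orbit of almost every point of $K$ tends to the postcritical set of $f$.}
\end{equation}

\subsection{A self-similar system}

\begin{lem}\label{lem-ifs}
There are smooth Jordan domains $\MN\Supset D_0\Supset D_1\Supset\dots\Supset D_6\supset K$ such that each $f:D_{j+1}\to D_j$ is quadratic-like, and there are $p=p_0^m\geq2$, $\lambda=\lambda_0^m$ and univalent maps $\psi_1,\dots,\psi_p$ on $D_0$, such that:
\begin{enumerate}
\item $\psi_p(z)=\lambda z$, $f\circ\psi_i=\psi_{i+1}$ for $i<p$, and $f\circ\psi_p=\psi_1\circ f$ on $D_1$;
\item the sets $\psi_i(D_0)$ are pairwise disjoint and relatively compact in $D_6$, and each $\psi_i$ is $\frac14$-Lipschitz.
\end{enumerate}
\end{lem}

\begin{proof}
For $1\leq i\leq p_0^m$, let $\psi_{m,i}$ be the branch of $z\mapsto f^{-(p_0^m-i)}(\lambda_0^mz)$ which maps $K$ onto $f^i(\lambda_0^mK)$. By Theorem \ref{thm-hyp}(a) it is univalent on $\MN$. Replace $\MN$ by a relatively compact Jordan neighborhood of $K$.

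Then $\max_i\diam\psi_{m,i}(\MN)\to0$ as $m\to\infty$. Otherwise, by Koebe's theorem, a fixed disk would be mapped into $\lambda_0^m\MN$ by iterates $f^T$, for infinitely many $m$. If $T$ is unbounded, the disk lies in $K$. If $T$ is bounded, some iterate is constant. Both are impossible.

The combinatorics is primitive, so we can shrink $\MN$ until the sets $\psi_{1,i}(\MN)$ are disjoint. We have $\psi_{m,i}(K)\subset K$. Hence the preimage $D_0\Subset\MN$ of the range of $f$ under a high iterate satisfies $\psi_{m,i}(D_0)\subset\MN$ for all $m$ and $i$. Near $K$, and therefore on $D_0$, the maps $\psi_{m,i}$ are the $m$-fold compositions of the maps $\psi_{1,j}$. By induction, for each $m$ the sets $\psi_{m,i}(D_0)$ are disjoint. Put $D_j=f^{-j}(D_0)$ and $\psi_i=\psi_{m,i}$ with $m$ large. The identities in (a) hold near $K$ and extend analytically.
\end{proof}

Put $U=D_6$. For a sequence $w=(i_1,\dots,i_m)$ of length $|w|=m\geq0$, let $\psi_w=\psi_{i_1}\circ\dots\circ\psi_{i_m}$. Define
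\[
\MU_m=\bigcup_{|w|=m}\psi_w(U),\qquad \MP=\bigcap_{m\geq0}\MU_m,\qquad E=U\setminus\MU_1.
\]
Then $U\setminus\MP$ is the disjoint union of the sets $\psi_w(E)$. The compact set $\MP$ contains $0$, and $f(\MP)\subset\MP$ by Lemma \ref{lem-ifs}(a). So it contains the postcritical set. Lemma \ref{lem-ifs} also gives, for all $m\geq0$,
\begin{equation}\label{equ-selfsim}
\MP\cap\lambda^mD_0=\lambda^m\MP,\qquad f^{p^m}(\lambda^mz)=\lambda^mf(z)\quad(z\in D_1),
\end{equation}
and for $m\geq1$ the intermediate iterates in the second formula lie in $U$. By Koebe's theorem, $\psi_w(E)$ occupies a definite proportion of $\psi_w(U)$. Hence there is $\theta<1$ with
\begin{equation}\label{equ-area}
\area\MU_m\leq\theta^m\area U.
\end{equation}
Fix $r_0>0$ such that the closed $r_0$-neighborhood $E'$ of $E$ lies in $D_5\setminus\MP$.

\section{Outline of the proof of the Main Theorem}

We state four propositions here and prove them in the following sections.

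\begin{defi}[H\'enon-like maps]
For a holomorphic function $\varphi(x,y)$, put $F_\varphi(x,y)=(\varphi(x,y),x)$. Let $\MB$ be the affine Banach space of bounded holomorphic functions $\varphi$ on $D_3^2$ such that $\varphi(\cdot,0)$ is normalized. Let $\MB_1\subset\MB$ consist of the functions which do not depend on $y$. Thus $f\in\MB_1$, and $R=R_0^m$, with $m$ as in Lemma \ref{lem-ifs}, acts near $f$ in $\MB_1$.
\end{defi}

\begin{prop}[Renormalization]\label{prop-renorm}
For $\varphi\in\MB$ close to $f$ there are $\RR\varphi\in\MB$ and an injective holomorphic map $\chi_\varphi:D_1^2\to\C^2$, both holomorphic in $\varphi$, such that:
\begin{enumerate}
\item $F_\varphi^i\circ\chi_\varphi(D_1^2)\Subset D_3^2$ for $0\leq i<p$, and $\chi_\varphi\circ F_{\RR\varphi}=F_\varphi^p\circ\chi_\varphi$ on $D_3^2$;
\item $\RR=R$ on $\MB_1$, and $\chi_f(x,y)=(\psi_1(x),\lambda y)$;
\item the local stable manifold $\MW^s$ of $f$ is the zero set of a holomorphic function $\Lambda$, and there is $\rho<1$ with $\|\RR^n\varphi-f\|=O(\rho^n)$ for $\varphi\in\MW^s$.
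\end{enumerate}
\end{prop}

\begin{defi}
A H\'enon map $H$ is \emph{of Feigenbaum type} if there are $q\geq1$, $\varphi\in\MW^s$ and an injective holomorphic map $\Theta:D_1^2\to\C^2$ with $\Theta\circ F_\varphi=H^q\circ\Theta$ on $D_3^2$.
\end{defi}

\begin{prop}[Existence]\label{prop-exist}
H\'enon maps of Feigenbaum type exist for the Jacobians and degrees listed in the Main Theorem.
\end{prop}

These two propositions are proved in \S\ref{sec-renorm}. The next one concerns only $f$.

\begin{defi}[Words]
Consider the three \emph{letters}
\[
A(z)=f(z)\ \text{on }D_5,\qquad Z(z)=z/\lambda\ \text{on }\lambda D_5,\qquad Z^{-1}(z)=\lambda z\ \text{on }D_4.
\]
A \emph{word} is a finite composition of letters, without cancellations. It is \emph{defined} at a point if every letter is applied inside its domain. Its \emph{length} $N$ is the number of letters. The \emph{level} starts at $0$, is raised by one by $Z$, and is lowered by one by $Z^{-1}$. The final level is the \emph{gain} $\Delta$. For example, $\psi_i^{-1}=Z\circ A^{p-i}$ has gain $1$.
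\end{defi}

\begin{defi}[Moves]
For $z\in E'$ with $f(z)\notin\MP$, put
\[
S(z)=\begin{cases}
\lambda f(z) & \text{if } f(z)\notin U,\\
\psi_w^{-1}(f(z)) & \text{if } f(z)\in\psi_w(E).
\end{cases}
\]
In both cases $S(z)\in E$. Such a \emph{step} is a word which begins with $A$ and has gain $-1$ or $|w|$, respectively. By \eqref{equ-area}, all iterates of $S$ are defined almost everywhere in $E'$. A \emph{move} with \emph{base} $z\in E'$ is the word $g$ formed by the first $j\geq1$ steps of $z$. Its \emph{end} is $\zeta=S^j(z)\in E$.
\end{defi}

In Lemma \ref{lem-pull} we fix $r\in(0,r_0/8)$ such that, for every move, the branch of $g^{-1}$ sending $\zeta$ to $z$ is univalent on $\D(\zeta,8r)$, and the word is defined on the image. We write
\[
W=g^{-1}(\D(\zeta,r/2)),\qquad \wh W=g^{-1}(\D(\zeta,4r)),\qquad v=|g'(z)|^{-2}.
\]

\begin{prop}[Weighted covering]\label{prop-cover}
Let $\sigma=\theta^{1/p}$. For every $\varepsilon>0$ and $s_0>1$ there are $s\in(1,s_0)$, $k\geq1$, $C>0$ and a countable family of moves $g_i$ such that:
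\begin{enumerate}
\item the sets $W_i$ cover almost all of $E'$, and $\diam\wh W_i\leq r/10$;
\item the level never drops below $-k$ along $g_i$;
\item $\sum_i v_i\,s^{-\Delta_i}\leq\varepsilon$;
\item $\sum_{N_i>N}v_i\leq C\sigma^N$ for all $N\geq0$.
\end{enumerate}
\end{prop}

This is proved in \S\ref{sec-cover}, using the estimates of \S\ref{sec-moves}.

Now let $H$ be of Feigenbaum type. Put $\varphi_n=\RR^n\varphi$, $F_n=F_{\varphi_n}$, $\chi_n=\chi_{\varphi_n}$, $q_n=qp^n$ and $\Theta_n=\Theta\circ\chi_0\circ\dots\circ\chi_{n-1}$. By Proposition \ref{prop-renorm}(a), $\Theta_n$ is injective on $D_1^2$ and
\begin{equation}\label{equ-conj}
\Theta_n\circ F_n=H^{q_n}\circ\Theta_n\quad\text{on }D_3^2.
\end{equation}

\begin{defi}[Plaques]
A \emph{plaque of level $n$} is a graph $\{(\xi(y),y):y\in\D(\zeta,2r)\}$, where $\zeta\in E$ and $\xi$ is holomorphic with $|\xi-f|\leq\rho^{n/2}$. Its \emph{core} is the disk $\D(\zeta,r)$.
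\end{defi}

\begin{prop}[Area in plaques]\label{prop-plaque}
Let $H$ be of Feigenbaum type. There is a Cantor set $\MO$ with the following property. For all large $n$ and every plaque of level $n$, the points $y$ of the core such that $\bz=\Theta_n(\xi(y),y)$ satisfies $\bz\in J^+$ and $\omega(\bz)=\MO$ fill at least half of the area of the core.
\end{prop}

This proposition and the Main Theorem are proved in \S\ref{sec-final}, after the moves have been lifted to $\C^2$ in \S\ref{sec-lift}.

\section{Renormalization of H\'enon-like maps}\label{sec-renorm}

An orbit of $F_\varphi$ is a sequence with $x_{j+1}=\varphi(x_j,x_{j-1})$. The renormalization keeps every $q$-th term of this sequence.

\begin{lem}\label{lem-pre}
Let $g$ be bounded and holomorphic on a domain $\Omega$, and let $q\geq2$. Suppose that $\psi$ is univalent on $D_0$, that $g^i\circ\psi(D_0)\Subset\Omega$ for $0\leq i<q$, and that
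\[
g^{q-1}(\psi(z))=\mu z\ \text{ on }D_0,\qquad g(\mu z)=\psi(\wt g(z))\ \text{ on }D_2,
\]
where $\wt g:D_2\to D_0$ is normalized and $\wt g(D_3)\Subset D_1$. Then for $\varphi$ close to $g$ on $\Omega^2$ there are $\wt\varphi\in\MB$ and an injective map $\chi$ on $D_1^2$, both holomorphic in $\varphi$, such that
\[
F_\varphi^i\circ\chi(D_1^2)\Subset\Omega^2\quad(0\leq i<q),\qquad \chi\circ F_{\wt\varphi}=F_\varphi^q\circ\chi\ \text{ on }D_3^2.
\]
For $\varphi=g$ we have $\wt\varphi=\wt g$ and $\chi(x,y)=(\psi(x),\mu y)$. If $\varphi$ does not depend on $y$, then $\wt\varphi$ is the normalized rescaling of $\varphi^q$. In general, $\|\partial_y\wt\varphi\|=O(\|\varphi-g\|^q)$.
\end{lem}

\begin{proof}
For $\varphi=g$, the map $(x_1,x_0)\mapsto(x_q,x_0)$ is biholomorphic from $\psi(D_0)\times\mu D_0$ onto $(\mu D_0)^2$. So for $\varphi$ close to $g$ it has an inverse branch $\wh\chi$ on a fixed neighborhood of the closure of $(\mu D_1)^2$.

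Let $(x_q,x_0)$ lie in a small fixed neighborhood of the closure of $(\mu D_3)^2$. Then $(x_{q+1},x_q)$ is close to $(\psi(\wt g(x_q/\mu)),x_q)$, so it lies in the image of $\wh\chi$. Hence $x_{2q}=\wh\varphi(x_q,x_0)$ is defined, and $\wh\chi\circ F_{\wh\varphi}=F_\varphi^q\circ\wh\chi$.

By the implicit function theorem there is a unique affine map $a(z)=\mu'z+\nu$, close to $z\mapsto\mu z$, with $\partial_x\wh\varphi(\nu,\nu)=0$ and $\mu'\partial_x^2\wh\varphi(\nu,\nu)=2$. Put
\[
\wt\varphi(x,y)=a^{-1}(\wh\varphi(a(x),a(y))),\qquad \chi(x,y)=\wh\chi(a(x),a(y)).
\]
Throughout, $\varphi$ is evaluated on a compact subset of $\Omega^2$, so these objects are holomorphic in $\varphi$.

The Jacobian of $F_\varphi$ is $-\partial_y\varphi$, which is $O(\|\varphi-g\|)$ on that compact set. The Jacobian of $\chi$ is bounded and bounded away from zero. The last estimate follows by taking Jacobians in the conjugacy.
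\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-renorm}]
Apply Lemma \ref{lem-pre} with $g=\wt g=f$, $\Omega=D_3$, $q=p$ and $\psi=\psi_1$. This gives (a) and (b). Since $p\geq2$, the estimate on $\partial_y\wt\varphi$ shows that $D\RR(f)$ takes its values in the tangent space of $\MB_1$. So $D\RR(f)$ is block triangular, with diagonal blocks $DR(f)$ and $0$. By Theorem \ref{thm-hyp}(b), $f$ is a hyperbolic fixed point of $\RR$ with one unstable direction. Part (c) is the stable manifold theorem for holomorphic maps of Banach spaces.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-exist}]
Let $\Omega=\D(0,4)$. By Theorem \ref{thm-hyp}(a), Lemma \ref{lem-pre} applies to $g=Q_{c_*}$ and $q=p_0^m$ for large $m$, and $\wt g=R_0^mQ_{c_*}$ lies in $\MW^s$. Fix such an $m$.

The holomorphic function $c\mapsto\Lambda(\wt{Q_c})$ vanishes at $c_*$. At any nearby zero, the renormalization of $Q_c$ is hybrid equivalent to $f$. Straightening is injective on a small copy of the Mandelbrot set \cite{DH85}, so $c_*$ is an isolated zero. By Rouch\'e's theorem there is $\delta>0$ with the following property:
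\begin{itemize}
\item[($*$)] If $(\varphi_c)_{|c-c_*|<1}$ is a holomorphic family on $\Omega^2$ with $|\varphi_c(x,y)-Q_c(x)|<\delta$, then $\wt{\varphi_c}\in\MW^s$ for some $c$.
\end{itemize}

For part (b) of the Main Theorem, apply ($*$) to $\varphi_c=x^2+c+\tau x^d-by$ and take $\Theta=\chi$. Here $\tau=0$ if $d=2$, and $\tau\neq0$ is small and fixed if $d>2$.

For part (a), let $0<|b|<1$ and let $\ell$ be a large integer. Consider the recurrence $u_{j+1}=P_j(u_j)-bu_{j-1}$, where
\[
P_j(u)=\begin{cases}(1-b)(u^2+c)+2bu&\text{if }\ell\mid j,\\ (1+b)u&\text{otherwise.}\end{cases}
\]
For $0\leq j\leq\ell$ we have $u_j=\alpha+(u_0-\alpha)b^j$, with $\alpha=(u_1-bu_0)/(1-b)$. So $(u_1,u_0)\mapsto(x,y):=(u_\ell,u_0)$ is a linear isomorphism. For $|x|,|y|\leq40$ and $|c-c_*|\leq1$ we get, uniformly as $\ell\to\infty$,
\begin{gather*}
u_{\ell-1}=x+O(|b|^\ell),\qquad u_{\ell+1}=(1-b)(x^2+c)+bx+O(|b|^\ell),\\
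u_{2\ell}=x^2+c+O(|b|^\ell).
\end{gather*}
Fix $\ell$ such that the last error is less than $\delta/2$. Take $M$ such that $|u_j|<M-1$ for all these orbits and $0\leq j\leq2\ell$.

Put $e_j=3Mj$ for $0\leq j<\ell$, and extend this sequence periodically. On the disk $|x-e_j|\leq M$ consider the function $e_{j+1}+be_{j-1}+P_j(x-e_j)$. With this function in place of $Q$, the recurrence $x_{j+1}=Q(x_j)-bx_{j-1}$ becomes the one above in the variables $u_j=x_j-e_j$. The function is affine in $c$. By Runge's theorem it is a uniform limit, on these $\ell$ disjoint disks, of polynomials $Q^{(0)}+cQ^{(1)}$.

Let $H_c$ be the H\'enon map of Jacobian $b$ given by a good enough approximation. The map $(x_1,x_0)\mapsto(x_\ell,x_0)$ has an inverse branch $\Theta_c'$ on $\D(0,30)^2$. Writing $x_{2\ell}=\varphi_c(x_\ell,x_0)$, we obtain $|\varphi_c-Q_c|<\delta$ and $\Theta'_c\circ F_{\varphi_c}=H_c^\ell\circ\Theta_c'$ on $\Omega^2$. Choose $c$ by ($*$). Then $H_c$ is of Feigenbaum type, with $\Theta=\Theta_c'\circ\chi$.
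\end{proof}

\section{Estimates on moves}\label{sec-moves}

Here $f$ denotes the map $D_5\to D_4$. Let $g$ be a word along which the level stays at least $-k$, where $k\geq0$. To a point $y$ at level $\nu$ attach the point $\lambda^{\nu+k}y$. The letters $Z^{\pm1}$ do not change the attached point. By \eqref{equ-selfsim}, the letter $A$ moves it by $f^{p^{\nu+k}}$. Therefore, wherever $g$ is defined,
\begin{equation}\label{equ-unfold}
\lambda^{\Delta+k}g(y)=f^T(\lambda^ky),
\end{equation}
where $T$ is at least the number of letters $A$ in $g$.

\begin{lem}\label{lem-pull}
There is $r\in(0,r_0/8)$ such that the following holds for every move. The branch of $g^{-1}$ sending $\zeta$ to $z$ is univalent on $\D(\zeta,8r)$, and the word $g$ is defined on the image. All intermediate images of this set have diameter less than $\dist(K,\partial U)$.
\end{lem}

\begin{proof}
Choose $k$ as above. By \eqref{equ-selfsim}, the disk $\lambda^{\Delta+k}\D(\zeta,r_0)$ lies in $D_5\setminus\MP$. So every branch of an iterate of $f^{-1}$ on this disk is univalent and omits $0$. It follows that the inverse of any final part of the word extends from a neighborhood of $\zeta$ to a univalent map $h$ on $\D(\zeta,r_0)$, which omits $0$ and satisfies $h(\zeta)\in D_4$. By Koebe's theorem, $\diam h(\D(\zeta,8r))=O(r)$, uniformly over all moves.

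Along the orbit of the base, $A$ is applied in $E'\cup\overline U$, $Z$ in $\lambda\overline U$, and $Z^{-1}$ in $f(E')$. These are compact subsets of the domains of the letters. So any small $r$ works.
\end{proof}

Since $\lambda K\subset K$, the union
\[
\wt K=\bigcup_{k\geq0}\lambda^{-k}K
\]
is increasing. By \eqref{equ-selfsim}, every letter maps points of $\wt K$ to $\wt K$.

\begin{lem}\label{lem-drop}
\begin{enumerate}
\item If a move reaches the level $-k-1$, where $k\geq0$, then $\wh W\cap\lambda^{-k}K=\emptyset$.
\item If an open disk $B$ meets $\wt K$, then the moves with $B\subset\wh W$ have bounded length.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $g_0$ be the part of the word before the level first drops to $-k-1$. It has gain $-k$, and it maps the base outside $U$. By Lemma \ref{lem-pull}, $g_0(\wh W)$ is disjoint from $K$. By \eqref{equ-unfold}, $g_0$ maps $\wh W\cap\lambda^{-k}K$ into $K$. So this intersection is empty.

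(b) Suppose that $B$ meets $\lambda^{-k}K$. By (a), the level stays at least $-k$, so \eqref{equ-unfold} holds on $B$. Since $\lambda^kB\not\subset K$, the number $T$ is bounded. This bounds the number of letters $A$, and hence the number of letters $Z^{-1}$. The inclusion $f^T(\lambda^kB)\subset\lambda^{\Delta+k}D_5$ then bounds $\Delta$, and hence the number of letters $Z$.
\end{proof}

The next lemma is the only place where the positive area of $K$ is used. It is a form of the ``black hole'' property of \cite{AL08}.

\begin{lem}\label{lem-full}
The set $\wt K$ has full measure in $\C$. Moreover, $\diam\wh W\to0$ uniformly as the length of the move tends to infinity.
\end{lem}

\begin{proof}
By Koebe's theorem, $\wh W$ contains a disk centered at the base whose radius is comparable to $\diam\wh W$.

The set $K$ has positive area and $\MP$ has zero area. So $K$ meets some $\psi_w(E)$ in a set of positive area, and therefore $\wt K\cap E$ has positive area. Take a density point $z\in\wt K\cap E$ of $\wt K$ at which all iterates of $S$ are defined. By Lemma \ref{lem-drop}(b), the sets $\wh W$ of the moves with base $z$ shrink to $z$. By bounded distortion, the density of $\wt K$ in $\D(S^j(z),r)$ tends to $1$. Passing to a limit point of $S^j(z)$, we find a disk $B$ in which $\wt K$ has full measure.

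For some $k$, the disk $\lambda^kB$ meets the Julia set $K$. Its images under the iterates of $f$ then cover $D_4$. So $\wt K$ has full measure in $D_4$, and by scaling it has full measure in $\C$.

In particular, every open disk meets $\wt K$. If the second assertion failed, the sets $\wh W$ of arbitrarily long moves would contain a fixed disk. This contradicts Lemma \ref{lem-drop}(b).
\end{proof}

\section{The weighted covering}\label{sec-cover}

\begin{proof}[Proof of Proposition \ref{prop-cover}]
Let $j_0\geq k\geq1$ be integers to be chosen. For almost every $z\in E'$, follow the steps of $z$, and stop after the first step at which one of the following happens:
\begin{itemize}
\item[(I)] the level is at least $k$;
\item[(II)] the level is $-k$;
\item[(III)] the level is in $(-k,k)$, and $j_0$ steps have been made.
\end{itemize}
This assigns a move to $z$, and (b) holds for it. The move has length at least $k$. By Lemma \ref{lem-full}, $\diam\wh W\leq r/10$ if $k$ is large.

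Attach to this move the disk $B=\D(z,r\sqrt v/50)$. By the Koebe one-quarter theorem, the concentric disk $5B$ lies in $W$. Vitali's covering lemma gives countably many of these moves $g_i$ such that the disks $B_i$ are disjoint and the disks $5B_i$ cover almost all of $E'$. This proves (a). For any set $I$ of indices,
\begin{equation}\label{equ-vitali}
\sum_{i\in I}v_i\leq\frac{2500}{\pi r^2}\,\area\bigcup_{i\in I}\wh W_i.
\end{equation}
Since $\wh W_i\subset D_5$, we have $\sum v_i\leq C_0$, with $C_0$ independent of $k$ and $j_0$.

\medskip
\emph{Proof of (c).} Fix $M>\max\{1,3C_0/\varepsilon\}$ and put $s=M^{1/k}$. For large $k$ we have $s<s_0$. The moves of type (I) contribute at most $C_0/M<\varepsilon/3$. For the other moves, $s^{-\Delta_i}\leq M$.

For type (II), Lemma \ref{lem-drop}(a) gives $\wh W_i\subset D_5\setminus\lambda^{-k+1}K$. By Lemma \ref{lem-full}, the area of the last set tends to $0$ as $k\to\infty$. By \eqref{equ-vitali} we can fix $k$ such that type (II) contributes at most $\varepsilon/3$, whatever $j_0$ is.

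By \eqref{equ-selfsim}, the compact sets $\lambda^mE'$ with $0\leq m\leq2k$ are at some distance $\delta_k>0$ from $\MP$. For type (III), formula \eqref{equ-unfold} shows that $\lambda^k\wh W_i$ is contained in
\[
Y_{j_0}=\{y:\ f^T(y)\text{ is defined and }\dist(f^T(y),\MP)\geq\delta_k\text{ for some }T\geq j_0\}.
\]
These bounded sets decrease as $j_0$ grows. Their intersection consists of points of $K$ whose orbits do not tend to $\MP$, so it has zero area by \eqref{equ-attr}. We fix $j_0$ so large that type (III) contributes at most $\varepsilon/3$.

\medskip
\emph{Proof of (d).} All steps of $g_i$ except the last have gain less than $2k$. So there is $N'$, depending on $k$ and $j_0$, such that every $g_i$ of length larger than $N'$ has the form $\psi_w^{-1}\circ h$. Here $|w|\geq1$, $N_i\leq N'+p|w|$, and $h$ is one of the finitely many words of length at most $N'$. We have
\[
h(B_i)\subset\psi_w(D_5)\subset\MU_{|w|-1}.
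\]
The word $h$ consists of fewer than $j_0$ steps followed by $A$. Since $|f'|$ is bounded below on $E'$ and the maps $\psi_j$ are contractions, $|h'|\geq\kappa$ at the center of $B_i$, for some $\kappa=\kappa(j_0)>0$. As $h$ is univalent on $B_i$, this gives $\area h(B_i)\geq\kappa^2\area B_i$.

The disks $B_i$ are disjoint, and each $h$ is at most $2^{N'}$-to-one. Hence the total area of the disks $B_i$ with $|w|\geq m$ is $O(\area\MU_{m-1})$, which is $O(\theta^m)$ by \eqref{equ-area}. Taking for $m$ the least integer larger than $(N-N')/p$, we obtain (d).
\end{proof}

\section{Lifting the moves to $\C^2$}\label{sec-lift}

From now on $H$ is of Feigenbaum type. By Proposition \ref{prop-renorm}, both $\|\varphi_n-f\|$ and $\|\chi_n-\chi_f\|$ are at most $\epsilon_n=C_H\rho^n$, for some constant $C_H$.

\begin{defi}[Lifts]
At level $n$, the \emph{lifts} of the letters $A$, $Z$ and $Z^{-1}$ are $F_n$, $\chi_n^{-1}$ and $\chi_{n-1}$. They lead to the levels $n$, $n+1$ and $n-1$. The lift $\bg$ of a word $g$, started at level $n$, is the composition of the lifts of its letters.
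\end{defi}

By \eqref{equ-conj}, there is $T\geq0$ such that, wherever $\bg$ is defined,
\begin{equation}\label{equ-orbit}
\Theta_{n+\Delta}\circ\bg=H^T\circ\Theta_n.
\end{equation}
Put $\iota(y)=(f(y),y)$ and $\dev(x,y)=|x-f(y)|$.

\begin{lem}\label{lem-letter}
There are $L>1$ and $\delta_0>0$ with the following property for all large $n$. Let $y$ lie in the domain of a letter $a$, and let $\|\bz-\iota(y)\|\leq\delta_0$. Then the lift $\mathbf a$ of $a$ at level $n$ is defined at $\bz$, and
\begin{align*}
\|\mathbf a(\bz)-\iota(a(y))\|&\leq L\max\{\|\bz-\iota(y)\|,\ \epsilon_{n-1}\},\\
\dev\mathbf a(\bz)&\leq L\max\{\dev\bz,\ \epsilon_{n-1}\}.
\end{align*}
If $a=A$, then $\dev\mathbf a(\bz)\leq\epsilon_n$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-ifs}(a),
\[
F_f\circ\iota=\iota\circ A,\qquad \chi_f^{-1}\circ\iota=\iota\circ Z,\qquad \chi_f\circ\iota=\iota\circ Z^{-1}
\]
on the domains of the letters. The images of these domains under $\iota$ are relatively compact in $D_3^2$, $\chi_f(D_2^2)$ and $D_1^2$, respectively. On these three sets, the lifts are defined and are $O(\epsilon_{n-1})$-close to $F_f$, $\chi_f^{-1}$ and $\chi_f$. This gives the first inequality.

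We have $\dev\chi_f(x,y)=|\psi_1(x)-\psi_1(f(y))|$, which is comparable to $\dev(x,y)$. This gives the second inequality for $Z^{\pm1}$. Finally, $\dev F_n(x,y)=|\varphi_n(x,y)-f(x)|\leq\epsilon_n$.
\end{proof}

Fix $\gamma\in(0,\frac14]$ with $L^\gamma\leq\rho^{-1/8}$. By Koebe's theorem there is an absolute constant $C_1$ such that, for every move,
\[
4\,|(g^{-1})'|^2\leq C_1v\quad\text{on }\D(\zeta,3r).
\]
Apply Proposition \ref{prop-cover} with
\begin{equation}\label{equ-choice}
\varepsilon=\frac1{2C_1},\qquad s_0=\sigma^{-\gamma}.
\end{equation}
This fixes $s$, $k$ and the moves $g_i$, with ends $\zeta_i$. We call $i$ \emph{usable} for a plaque of level $n$ if $N_i\leq\gamma n$ and $W_i$ meets the core.

\begin{lem}\label{lem-lift}
Let $n$ be large, and let $i$ be usable for a plaque $(\xi(y),y)$ of level $n$. Then there are a plaque $(\xi_i(y),y)$ of level $n+\Delta_i$ over $\D(\zeta_i,2r)$ and a univalent map $h_i:\D(\zeta_i,2r)\to\wh W_i$ such that
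\[
\bg_i\big(\xi(h_i(y)),h_i(y)\big)=(\xi_i(y),y),\qquad |h_i'|^2\leq C_1v_i,\qquad W_i\subset h_i(\D(\zeta_i,r)).
\]
\end{lem}

\begin{proof}
Since $\diam\wh W_i\leq r/10$, the function $\xi$ is defined on $\wh W_i$. All levels visited are at least $n-k$. We apply Lemma \ref{lem-letter} $N_i$ times. For large $n$ it shows that $\bg_i$ is defined on the graph of $\xi$ over $\wh W_i$, and that there
\[
\|\bg_i(\xi(y),y)-\iota(g_i(y))\|\leq L^{\gamma n}\max\{\rho^{n/2},\epsilon_{n-k-1}\}\leq\rho^{3n/8}<r/100.
\]
The first letter of the move is $A$, after which the deviation no longer depends on $\xi$. So for large $n$,
\[
\dev\bg_i(\xi(y),y)\leq L^{\gamma n}\epsilon_{n-k-1}=O(\rho^{7n/8})\leq\rho^{5n/8}\leq\rho^{(n+\Delta_i)/2},
\]
where we used $\Delta_i\leq N_i\leq n/4$.

The map $u\mapsto\pi_2\bg_i(\xi(g_i^{-1}(u)),g_i^{-1}(u))$ is within $r/100$ of the identity on $\D(\zeta_i,4r)$. By Cauchy's estimate it is injective on $\D(\zeta_i,3r)$. By Rouch\'e's theorem it has an inverse $t:\D(\zeta_i,2r)\to\D(\zeta_i,3r)$. This inverse satisfies $|t'|\leq2$ and $t(\D(\zeta_i,r))\supset\D(\zeta_i,r/2)$. Put $h_i=g_i^{-1}\circ t$ and $\xi_i=\pi_1\bg_i(\xi\circ h_i,h_i)$.
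\end{proof}

\begin{lem}\label{lem-meet}
If $n$ is large, then every plaque of level $n$ has a point $y$ in its core with $\Theta_n(\xi(y),y)\in J^+$.
\end{lem}

\begin{proof}
Let $\beta\in K$ be a fixed point of $f$. It is repelling, and its preimages are dense in $K$. By Lemma \ref{lem-full} and the compactness of $\overline E$, there are integers $m,T$ and a finite set $Y\subset E'\cap\lambda^{-m}K$ such that $Y$ meets every disk $\D(\zeta,r/2)$ with $\zeta\in E$, and $f^T(\lambda^my_0)=\beta$ for all $y_0\in Y$. The word $g=A^T\circ Z^{-m}$ is defined near $Y$.

The fixed point $(\beta,\beta)$ of $F_f$ has eigenvalues $f'(\beta)$ and $0$, and its local stable manifold is $\{x=\beta\}$. So for large $n$, the map $F_{n-m}$ has a saddle fixed point nearby. Its local stable manifold is a graph $x=\beta_n(y)$ over a fixed disk around $\beta$, and $\beta_n\to\beta$ uniformly.

Take $y_0\in Y\cap\D(\zeta,r/2)$. By Lemma \ref{lem-letter}, the function
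\[
y\longmapsto\pi_1\bg(\xi(y),y)-\beta_n\big(\pi_2\bg(\xi(y),y)\big)
\]
tends to $f^{T+1}(\lambda^my)-\beta$ near $y_0$ as $n\to\infty$, uniformly over all plaques. The limit is not constant and vanishes at $y_0$. By Rouch\'e's theorem, the function has a zero in the core when $n$ is large. By \eqref{equ-conj} and \eqref{equ-orbit}, the corresponding point lies on the stable manifold of a saddle cycle of $H$. Hence it lies in $J^+$.
\end{proof}

\section{Proofs of Proposition \ref{prop-plaque} and the Main Theorem}\label{sec-final}

\begin{proof}[Proof of Proposition \ref{prop-plaque}]
Fix $n_0>k$ such that Lemmas \ref{lem-lift} and \ref{lem-meet} hold for $n\geq n_0$.

Let $y$ be a point in the core of a plaque of level $n$. We say that $y$ is \emph{lost} if $n<n_0$, or if $y$ lies in no $W_i$ with $i$ usable. Otherwise, take the least usable $i$ with $y\in W_i$. The \emph{successor} of $y$ is $h_i^{-1}(y)$, a point in the core of the plaque $\xi_i$ of level $n+\Delta_i$. We say that $y$ \emph{survives} if it has an infinite sequence of successors.

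\medskip
\textbf{Step 1: most points survive.} For a plaque of level $n$, consider the points of the core which are lost after at most $j$ successions. Let $\ell_j(n)$ be the supremum of the area of this set over all plaques of level $n$, and put $\ell_{-1}=0$.

We have $\area W_i\leq\pi r^2C_1v_i$. By Proposition \ref{prop-cover}(a) and (d) and by \eqref{equ-choice}, the points which are lost at once have area at most $C_2\sigma^{\gamma n}\leq C_2s^{-n}$ when $n\geq n_0$, for a constant $C_2$. By Lemma \ref{lem-lift},
\[
\ell_j(n)\leq C_2s^{-n}+C_1\sum_iv_i\,\ell_{j-1}(n+\Delta_i)\qquad(n\geq n_0).
\]
Let $M_0=\max\{2C_2,\pi r^2s^{n_0}\}$. We claim that $\ell_j(n)\leq M_0s^{-n}$ for all $j$ and $n$. This is trivial for $n<n_0$. For $n\geq n_0$ it follows by induction on $j$, because $C_1\sum v_is^{-\Delta_i}\leq\frac12$. So for large $n$, the survivors fill at least half of the area of the core.

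Let $n_j(y)$ be the level of the $j$-th successor of $y$. The same induction shows that the integral of $s^{-n_j}$, over the points which have $j$ successors, is at most $2^{-j}\pi r^2s^{-n}$. Summing over $j$, we see that $n_j(y)\to\infty$ for almost every survivor.

\medskip
\textbf{Step 2: survivors lie in $J^+$.} The image of $h_i$ has diameter at most $r/10$ and meets the previous core. So $h_i$ maps $\D(\zeta_i,3r/2)$ into the disk of radius $3r/2$ concentric with the previous core, and $|h_i'|\leq\frac15$ on $\D(\zeta_i,3r/2)$.

Let $y$ be a survivor, with indices $i_1,i_2,\dots$. The composition $h_{i_1}\circ\dots\circ h_{i_j}$ maps the core of the $j$-th plaque onto a neighborhood of $y$ of diameter at most $2r\cdot5^{-j}$. By Lemma \ref{lem-meet}, formula \eqref{equ-orbit} and the invariance of $J^+$, this neighborhood contains a point $y'$ with $\Theta_n(\xi(y'),y')\in J^+$. Since $J^+$ is closed, $\Theta_n(\xi(y),y)\in J^+$.

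\medskip
\textbf{Step 3: the Cantor set.} Define
\[
\MO_m=\bigcup_{0\leq i<q_m}H^i\circ\Theta_m\big(\overline{D_2^2}\big),\qquad \MO=\bigcap_m\MO_m.
\]
For $0\leq j<p$ we have $H^{jq_m}\circ\Theta_{m+1}=\Theta_m\circ F_m^j\circ\chi_m$. So the compact sets $\MO_m$ are nested.

The maps $F_m^j\circ\chi_m$ are injective. As $m\to\infty$ they converge on $D_1^2$ to $(\psi_1(x),\lambda y)$ if $j=0$, and to $(\psi_{j+1}(x),\psi_j(x))$ if $j\geq1$. By Lemma \ref{lem-ifs}(b), for large $m$ they are $\frac12$-Lipschitz on $\overline{D_2^2}$ and map it to disjoint subsets of $D_3^2$. Hence the diameters of the $q_m$ pieces of $\MO_m$ tend to zero uniformly, and $\MO$ is a finite union of Cantor sets. So $\MO$ is a Cantor set.

Let $y$ be a survivor with $n_j(y)\to\infty$, put $\bz=\Theta_n(\xi(y),y)$, and fix $m$. From some moment on, all letters are applied to the successors of $y$ at levels at least $m$. Infinitely many of these letters are $A$. By Proposition \ref{prop-renorm}(a), each of them corresponds to a piece of an orbit of $F_m$ in $D_3^2$. So the orbit of $\bz$ eventually stays in $\MO_m$ and visits its pieces cyclically. Since $m$ is arbitrary, $\omega(\bz)=\MO$.
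\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take $H$ from Proposition \ref{prop-exist}, and let $\MO$ and a large $n$ be given by Proposition \ref{prop-plaque}. The set $G=\{\bz\in J^+:\omega(\bz)=\MO\}$ is Borel. Fix $\zeta\in E$. For $|t|<\rho^{n/2}$, the function $\xi=f+t$ defines a plaque of level $n$ over $\D(\zeta,2r)$. By Proposition \ref{prop-plaque} and Fubini's theorem, the set
\[
\{(t,y):\ |t|<\rho^{n/2},\ y\in\D(\zeta,r),\ \Theta_n(f(y)+t,y)\in G\}
\]
has positive volume. The map $(t,y)\mapsto\Theta_n(f(y)+t,y)$ is injective and holomorphic, hence biholomorphic onto its image. So $G$ has positive volume.
\end{proof}

\section{Remarks on the constants}

The constants are chosen in the following order. The map $f$ determines $p$, $\lambda$, $\theta$, $\sigma$, $r$ and $\rho$. Lemma \ref{lem-letter} gives $L$ and then $\gamma$. Formula \eqref{equ-choice} determines $k$ and $s$, and then $j_0$. The level $n_0$ is chosen last. It is essential that the rate $\sigma$ in Proposition \ref{prop-cover}(d) does not depend on $k$ and $j_0$, since $s$ has to be smaller than $\sigma^{-\gamma}$.

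The restriction $N_i\leq\gamma n$ is where the second dimension is felt. A plaque is close to the parabola $x=f(y)$, but it is not contained in it. The deviation is erased by the letter $A$ and amplified by the letter $Z$. So a lifted orbit cannot follow an arbitrarily close approach of the one-dimensional orbit to the critical point. The exponential convergence of the renormalizations makes the loss from such approaches summable.

The proof gives no explicit value of $b_d$, and the degree in part (a) of the Main Theorem depends on $b$. We do not know whether quadratic examples exist for every $0<|b|<1$, or whether any example exists with $|b|=1$.

\end{document}
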